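\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Extr}{\operatorname{Extr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Eigenfunction extrema on real-analytic surfaces]{The growth of eigenfunction extrema on real-analytic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

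\subjclass[2020]{Primary: 58J50; Secondary: 35P20, 32W20}

\keywords{Laplace eigenfunctions, critical points, extremum counting function, B\'ezout bound, Grauert tube}

\begin{abstract}
We bound the number of critical points of Laplace eigenfunctions on real-analytic surfaces. On every closed real-analytic surface $M$ of negative curvature, an eigenfunction with eigenvalue $\lambda$ has at most $(1+o(1))\Area(M)\lambda/2\pi$ critical points, and the $j$-th eigenfunction has at most $(1+o(1))j$ local extrema. This proves the conjectured B\'ezout bound for these surfaces. The constant is exact for the critical points of the holomorphic extension, which become equidistributed on $M$. The upper bound holds locally on any real-analytic surface, along any sequence of eigenfunctions whose semiclassical measures have full support.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A guiding principle of spectral geometry is that a Laplace eigenfunction $u_\lambda$ with eigenvalue $\lambda$ resembles a polynomial of degree $\sqrt\lambda$. For real-analytic metrics, Donnelly and Fefferman \cite{DF} confirmed this as far as the size of the nodal set is concerned. Applied to the $n$ equations $du_\lambda=0$ on a closed $n$-dimensional manifold, the principle and B\'ezout's theorem predict that
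\begin{equation}\label{bezout}
u_\lambda\text{ has at most }C\lambda^{n/2}\text{ isolated critical points}.
\end{equation}
Courant's theorem suggests the same order for the local extrema, but does not bound their number, since one nodal domain may contain many of them.

For smooth metrics \eqref{bezout} is false. Buhovsky, Logunov and Sodin \cite{BLS} found a metric on the two-torus with a sequence of eigenfunctions each having infinitely many isolated critical points. The estimates available in the smooth setting count only those critical points that are stable under perturbations of a given size \cite{PS,BPP}. As for lower bounds, the number of critical points may stay bounded on a torus \cite{JN}, while Gu and Yau \cite{GY} recently showed that it tends to infinity on all other closed orientable surfaces.

For real-analytic metrics, \eqref{bezout} was put forward by Zelditch \cite{Z3} and, for generic metrics, by Toth and Zelditch \cite{TZ}, who proved the corresponding bound for critical points on the boundary of an analytic plane domain. It is known when the eigenfunctions are polynomials or come from separation of variables. Beyond such cases, it is asked in \cite{BLS} whether there is any asymptotic bound in terms of $\lambda$. The difficulty is that B\'ezout's theorem has no transcendental version: the growth of two holomorphic functions does not control the number of their common zeros \cite{CS}.

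Qiu and Tian \cite{QT} studied the same question on fractals through the extremum counting function
\[
\Gamma(x)=\sup\{\#\Extr(u_\lambda):\ \lambda\leq x\}.
\]
On the Sierpinski gasket they used spectral decimation to show that $\Gamma$ has the same order as the eigenvalue counting function, and they recalled that the classical counterpart of their upper bound is open. Here we prove that counterpart for a class of surfaces on which no formula for the eigenfunctions is available.

Our main result is the following. It covers every closed real-analytic surface of negative curvature, and in particular every closed hyperbolic surface.

\begin{theorem}\label{thm1}
Let $M$ be a closed real-analytic surface with Anosov geodesic flow, and let $\eps>0$. If $\lambda$ is large enough, then every eigenfunction $u_\lambda$ has finitely many critical points, and
\begin{equation}\label{main}
\#\Crit(u_\lambda)\leq\Big(\frac{\Area(M)}{2\pi}+\eps\Big)\lambda,\qquad
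\#\Extr(u_\lambda)\leq\Big(\frac{\Area(M)}{4\pi}+\eps\Big)\lambda.
\end{equation}
\end{theorem}

By Weyl's law, the second inequality says that the $j$-th eigenfunction has at most $(1+o(1))j$ local extrema. Thus Courant's bound holds asymptotically, with the same constant, for extrema in place of nodal domains. We know of no earlier bound in terms of $\lambda$ for these counts on any negatively curved surface.

The constant $\Area(M)/2\pi$ is the one that algebraic geometry gives on the round sphere, where Kozhasov \cite{Ko} showed that it is attained. It is $\sqrt3$ times the constant for random spherical harmonics \cite{CMW}. Theorem \ref{thm3} below shows that it is exact when complex critical points are included.

We do not settle \eqref{bezout} for all analytic metrics. The proof uses both the dimension and a delocalization property of the eigenfunctions, and it gives no lower bound for the number of real critical points.

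\subsection{Notation and Theorems \ref{thm2} and \ref{thm3}}\label{subsec11}
A \emph{surface} $(M,g)$ is a connected real-analytic Riemannian manifold of dimension two without boundary. It need not be compact or complete. We write $dA$ for its area measure. An \emph{eigenfunction} is a non-trivial real solution of $-\Delta u=\lambda u$ on $M$. It extends holomorphically to a neighborhood of $M$ in a complexification $M^\C$, and we denote the extension by the same letter. When $M$ is closed, $M_t\subset M^\C$ is the Grauert tube of radius $t$ (see Section \ref{subsec21}).

\begin{definition}\label{def1}
(a). $\Crit(u)$ is the set of zeros of $du$ in $M$. As in \cite{QT}, $\Extr(u)$ is the collection of \emph{extreme sets}, that is, of components $A$ of level sets $u^{-1}(c)$ such that $u-c$ does not change sign near $A$. If $\Crit(u)$ is finite, these are the points of local maximum and minimum.

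(b). For a zero $p\in M^\C$ of $du$, let $m(p)=\dim\mathcal O_p/(\partial_1u,\partial_2u)$ be its multiplicity. Thus $m(p)\geq1$, and $m(p)<\infty$ exactly when $p$ is an isolated zero in $M^\C$. For $E\subset M^\C$, put
\[
N(u;E)=\sum_{p\in E,\ du(p)=0}m(p).
\]
\end{definition}

Let $u_j$ be eigenfunctions with eigenvalues $\lambda_j=k_j^2\to\infty$, bounded in $L^2_{\rm loc}(M)$. A \emph{semiclassical measure} of $(u_j)$ is a Radon measure $\mu$ on $T^*M$ such that, along a subsequence,
\[
\langle \mathrm{Op}_{1/k_j}(a)u_j,u_j\rangle\to\int a\,d\mu\quad\text{for all }a\in C_c^\infty(T^*M).
\]
Every subsequence has such a measure, and it is carried by the unit cosphere bundle $S^*M$ \cite[Chapter 5]{Zw}. We consider the following condition.

\medskip
\noindent{\bf (S)}: $(u_j)$ is bounded in $L^2_{\rm loc}(M)$, $\lambda_j\to\infty$, and every semiclassical measure of $(u_j)$ has support equal to $S^*M$.
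\medskip

\begin{theorem}\label{thm2}
If condition (S) holds, then for every compact set $E\subset M$,
\begin{equation}\label{local}
\limsup_{j\to\infty}\frac{N(u_j;E)}{\lambda_j}\leq\frac{\Area(E)}{2\pi}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm3}
Let $M$ be closed. There is $\tau>0$ such that, if condition (S) holds and $0<t<\tau$, then $N(u_j;M_t)/\lambda_j\to\Area(M)/2\pi$ and
\[
\frac1{\lambda_j}\sum_{p\in M_t,\ du_j(p)=0}m(p)\,\delta_p\longrightarrow\frac{dA}{2\pi}\quad\text{weakly on }M_t.
\]
\end{theorem}

Theorem \ref{thm3} is an analogue, in codimension two, of Zelditch's equidistribution theorem for complex nodal hypersurfaces \cite{Z2}.

On closed surfaces with Anosov geodesic flow, every normalized sequence of eigenfunctions with $\lambda_j\to\infty$ satisfies (S). This is a theorem of Dyatlov, Jin and Nonnenmacher \cite[Theorem 3]{DJN}, proved earlier in constant curvature in \cite{DJ}. Condition (S) also holds whenever the only semiclassical measure is the Liouville measure, which gives the next statement.

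\begin{corollary}\label{cor1}
The estimate \eqref{local} holds for

(a). a density one subsequence of any orthonormal eigenbasis of a closed surface with ergodic geodesic flow;

(b). a density one subsequence of any orthonormal Dirichlet eigenbasis of a bounded, piecewise smooth plane domain with ergodic billiard flow, with $E$ in the interior;

(c). the sequence of all Hecke--Maass cusp forms for $SL_2(\mathbb Z)$, with $E$ in the upper half-plane.
\end{corollary}

The proof rests on one observation. A B\'ezout bound can fail only if $du_j$ is abnormally small on a long connected subset of $M^\C$. In two complex dimensions, such a set carries enough Cauchy data to make $u_j$ abnormally small on an open set. Condition (S) forbids this.

The paper is organized as follows.

In Section \ref{sec2} we determine the growth of $u_j$ in the Grauert tube and state the preparatory Theorem \ref{thm4}, which makes the above observation precise. Its proof occupies Section \ref{sec3}.

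Theorems \ref{thm2} and \ref{thm3} are deduced in Section \ref{sec4}. Section \ref{sec5} contains the proofs of Theorem \ref{thm1} and Corollary \ref{cor1}.

\section{Eigenfunctions in the Grauert tube}\label{sec2}

From now on we write $k=k_j$. The symbol $o(1)$ refers to $j\to\infty$ and is uniform in the other variables.

\subsection{Preliminaries}\label{subsec21}

The metric $g$ extends to a holomorphic non-degenerate bilinear form near $M$ in $M^\C$. We denote the dual bilinear form on $(1,0)$-covectors by $\langle\cdot,\cdot\rangle$. The following facts are due to Guillemin--Stenzel \cite{GS} and Lempert--Sz\H oke \cite{LS}; their proofs are local on $M$.

Let $U\Subset M$ be open. For small $\tau>0$, the map $\mathcal E(x,v)=\exp_x(iv)$ is a diffeomorphism from $\{(x,v)\in TU:|v|<\tau\}$ onto an open set $U_\tau\subset M^\C$. Put $r(\mathcal E(x,v))=|v|$ and $\Pi(\mathcal E(x,v))=x$. Then:

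(G1). In analytic coordinates, $\mathcal E(x,v)=x+iv+O(|v|^2)$.

(G2). A unit speed geodesic $\gamma$ extends holomorphically by $\gamma(s+it)=\mathcal E(\gamma(s),t\gamma'(s))$. At this point, $r=|t|$ and $\Pi=\gamma(s)$.

(G3). At $\gamma(s+it)$ with $t>0$, we have $2\partial r=-i\,g(\gamma'(s+it),\cdot)$. In particular, $\langle2\partial r,2\partial r\rangle=-1$.

(G4). The function $r^2$ is smooth and strictly plurisubharmonic (psh), $r$ is psh, and $(dd^cr)^2=0$ outside $M$.

\noindent Property (G3) is the Gauss lemma applied to $r^2(\zeta)=-\frac14d^2(\zeta,\bar\zeta)$, where $d^2$ is the holomorphic extension of the squared distance. By (G4), compact analytic subsets of $U_\tau$ are finite.

If $(x_1,x_2)$ are analytic isothermal coordinates, then $z=x_1+ix_2$ and $w=x_1-ix_2$ are holomorphic coordinates on $M^\C$. We take $\tau$ so small that such charts cover $U_\tau$. In them $g=4q\,dz\,dw$, with $q$ holomorphic and nowhere zero, and $\langle p,p\rangle=p_zp_w/q$. The eigenvalue equation becomes
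\begin{equation}\label{pde}
u_{zw}+k^2qu=0.
\end{equation}
By (G3), neither $r_z$ nor $r_w$ vanishes outside $M$.

We normalize $dd^c=\frac i\pi\partial\bar\partial$ and use two standard facts from pluripotential theory (\cite{BT}, \cite[Chapter III]{De}).

(P1). For continuous psh functions $\psi,\psi'$, the measure $(dd^c\psi)^2$ is weakly continuous under locally uniform convergence, and
\[
(dd^c\psi)^2-(dd^c\psi')^2=dd^c\big[(\psi-\psi')\,dd^c(\psi+\psi')\big].
\]

(P2). Let $F$ be a holomorphic map from a complex surface to $\C^2$. Then $(dd^c\max(\log|F|,-L))^2$ is carried by $\{|F|=e^{-L}\}$. Near an isolated zero $p$ of $F$, it converges as $L\to\infty$ to $\delta_p$ times the multiplicity of $p$.

The next identity is well known. We include its proof to fix the constant.

\begin{lemma}\label{lmMA}
$(dd^cr)^2=dA/2\pi$, regarded as a measure carried by $M$.
\end{lemma}
\begin{proof}
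Fix an analytic chart and a real point $x_0$. By (G1), $\eps^{-1}r(x_0+\eps\zeta)$ converges locally uniformly to $|\Im\zeta|_{g(x_0)}$ as $\eps\to0$. For a convex function $\phi$ of $y=\Im\zeta$, we have $(dd^c\phi)^2=(2\pi^2)^{-1}\det D^2\phi\,dx\,dy$. For $\phi=|y|_{g(x_0)}$, the measure $\det D^2\phi\,dy$ is a point mass at $0$, whose weight is the area $\pi\sqrt{\det g(x_0)}$ of the dual unit ball.

By (P1), the $(dd^cr)^2$-mass of the coordinate ball of radius $\eps$ about $x_0$ is therefore asymptotic to $\pi\eps^2\sqrt{\det g(x_0)}/2\pi$. This holds at every $x_0$, so the lemma follows from (G4) by differentiation of measures.
\end{proof}

\subsection{The growth of the extensions}\label{subsec22}

On closed manifolds, the following upper bound is a consequence of a theorem of Boutet de Monvel \cite{Bo}; see \cite{Z2}. We need a local version.

\begin{proposition}\label{proU}
For every open $U\Subset M$ there is $\tau>0$ such that all eigenfunctions extend holomorphically to $U_\tau$, and every sequence $(u_j)$ bounded in $L^2_{\rm loc}(M)$, with $\lambda_j\to\infty$, satisfies
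\begin{equation}\label{upper}
|u_j|\leq e^{k(r+o(1))}\quad\text{on }U_\tau.
\end{equation}
\end{proposition}
\begin{proof}
Take $U\Subset U'\Subset U''\Subset M$. The function $u_j(x)e^{ks}$ is harmonic on $M\times\R$. By interior analytic estimates \cite{MN}, $u_j$ extends to a fixed tube $U''_{2\tau_1}$, and $|u_j|\leq e^{Ck}$ there. The extension exists in the same way for any eigenfunction. Ordinary elliptic estimates give $|u_j|\leq k^C$ on $U''$.

Decrease $\tau_1$ so that geodesics of length $\tau_1$ starting in $\overline{U'}$ stay in $U''$. For such a geodesic, $k^{-1}\log|u_j(\gamma(s+it))|$ is subharmonic in the rectangle $|s|<\tau_1$, $0<t<\tau_1$. It is at most $C$ there, and at most $o(1)$ on the side $t=0$. The other three sides have harmonic measure $O(t)$ at the point $it$. Hence, for some $K\geq1$,
\begin{equation}\label{crude}
|u_j|\leq e^{k(Kr+o(1))}\quad\text{on }\overline{U'_{\tau_1}}.
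\end{equation}

We now replace $K$ by $1$. Choose a smooth $\beta:M\to[0,1]$ with $\beta=0$ on $U$ and $\beta=1$ near $\partial U'$, and write $\beta$ also for $\beta\circ\Pi$. Let $\tau<\tau_1/2$, and let $B$ be smooth and non-decreasing, with $B=0$ on $[0,\tau]$ and $B(2\tau)=2K\tau$. For $\delta>0$, put
\[
\Phi=(1+\delta+K\beta^2)r+B(r).
\]
Then $\Phi\geq Kr$ on $\partial U'_{2\tau}$ and at real points. Outside $M$,
\[
2\partial\Phi=a\cdot2\partial r+2K\beta r\cdot2\partial\beta,\qquad a=1+\delta+K\beta^2+B'(r).
\]
By (G2) and (G3), $\langle2\partial r,2\partial\beta\rangle=-i\frac{d}{ds}\beta(\gamma(s))$ is purely imaginary. Since $a^2\geq(1+\delta)^2+2K\beta^2$, we obtain
\begin{equation}\label{nonchar}
\Re\langle2\partial\Phi,2\partial\Phi\rangle\leq-a^2+CK^2\tau^2\beta^2\leq-(1+\delta)^2
\end{equation}
on $U'_{2\tau}\setminus M$, once $\tau$ is fixed with $CK\tau^2\leq2$. This choice does not depend on $\delta$.

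Let $\zeta_j$ be a maximum point of $|u_j|e^{-k\Phi}$ on $\overline{U'_{2\tau}}$. Suppose that the maximum exceeds $e^{\eps k}$ along a subsequence, for some $\eps>0$. We may assume $\zeta_j\to\zeta_0$. By \eqref{crude}, $\Phi(\zeta_0)<Kr(\zeta_0)$, so $\zeta_0\in U'_{2\tau}\setminus M$. In coordinates $(z,w)$, put $p=2\partial\Phi(\zeta_0)$ and
\[
\tilde u_j(\eta)=u_j(\zeta_j+\eta/k)/u_j(\zeta_j).
\]
Maximality gives $|\tilde u_j(\eta)|\leq(1+o(1))|e^{p\cdot\eta}|$ on bounded sets. By Montel's and Liouville's theorems, $\tilde u_j\to e^{p\cdot\eta}$ locally uniformly. Passing to the limit in \eqref{pde} yields $\langle p,p\rangle=-1$, contrary to \eqref{nonchar}.

Thus $|u_j|\leq e^{k(\Phi+o(1))}$. On $U_\tau$ we have $\Phi=(1+\delta)r$, and $\delta$ is arbitrary.
\end{proof}

Condition (S) is used only through the next proposition. For quantum ergodic sequences on closed manifolds, it follows from the results of \cite{Z2}.

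\begin{proposition}\label{proL}
Assume (S), and let $U_\tau$ be as in Proposition \ref{proU}. For every non-empty open $O\subset U_\tau$ and every $\eps>0$, only finitely many $j$ satisfy
\begin{equation}\label{small}
|u_j|\leq e^{k(r-\eps)}\quad\text{on }O.
\end{equation}
\end{proposition}
\begin{proof}
Suppose that \eqref{small} holds along a subsequence. Choose $\mathcal E(x_0,t_0v_0)\in O$ with $|v_0|=1$ and $t_0>0$. There is $s_0>0$ such that, for all unit vectors $(x,v)$ near $(x_0,v_0)$, the geodesic $\gamma$ with initial data $(x,v)$ satisfies $\gamma(s+it_0)\in O$ for $|s|\leq s_0$.

The function $k^{-1}\log|u_j(\gamma(s+it))|-t$ is subharmonic in the rectangle $|s|<s_0$, $0<t<t_0$. It is at most $o(1)$ on the boundary by \eqref{upper}, and at most $-\eps$ on the side $t=t_0$. So it is bounded above by
\[
o(1)-\eps\cos\Big(\frac{\pi s}{2s_0}\Big)\frac{\sinh(\pi t/2s_0)}{\sinh(\pi t_0/2s_0)}.
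\]
Taking $s=0$, we find $\delta\in(0,1/3)$ such that $|u_j(\mathcal E(x,tv))|\leq e^{k((1-3\delta)t+o(1))}$ for $0\leq t\leq t_0$.

Use analytic coordinates centered at $x_0$ and orthonormal there. By (G1), $x+itv_0=\mathcal E(x',v')$ with $x'=x+O(t^2)$ and $v'=tv_0+O(t^2)$. Hence there are $b>0$ and $t_1\in(0,\delta]$ such that
\begin{equation}\label{wedge}
|u_j(x+itv_0)|\leq e^{k((1-2\delta)t+o(1))}\quad\text{for }|x|\leq3b,\ 0\leq t\leq t_1.
\end{equation}

Let $\chi\in C_c^\infty(\{|x|<3b\})$ equal $1$ for $|x|\leq2b$, and consider the FBI transform
\[
T_j(y,\xi)=\int e^{-ikx\cdot\xi-k(x-y)^2/2}\chi(x)u_j(x)\,dx.
\]
Let $\kappa\in C_c^\infty(\{|x|<2b\})$ satisfy $0\leq\kappa\leq1$ and equal $1$ for $|x|\leq b$. Since $\chi=1$ near $\supp\kappa$, we may move the contour to $x+it_1\kappa(x)v_0$. Suppose $|y|<b/2$ and $\xi\cdot v_0<-1+\delta$. By \eqref{wedge}, the new integrand is bounded by
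\[
\exp k\Big(-\delta t_1\kappa+\frac{t_1^2\kappa^2}2-\frac{|x-y|^2}2+o(1)\Big)
\leq\exp k\Big(-\min\Big\{\frac{\delta t_1}2,\frac{b^2}8\Big\}+o(1)\Big).
\]
So $T_j$ is exponentially small in a neighborhood of $(x_0,-v_0)\in S^*M$.

Along a further subsequence defining a semiclassical measure $\mu$, the measures $k^3|T_j|^2dy\,d\xi$ converge weakly to $\chi^2\mu$ times a positive smooth function; see \cite[Chapter 13]{Zw}. Therefore $\mu$ vanishes near $(x_0,-v_0)$, contrary to (S).
\end{proof}

\subsection{Statement of Theorem \ref{thm4}}\label{subsec23}

In Sections \ref{subsec23}, \ref{sec3} and \ref{sec4} we assume (S), and we assume that $M$ is oriented. The latter costs nothing: on passing to the orientation double cover, (S) is preserved and both sides of the statements in Theorems \ref{thm2} and \ref{thm3} are lifted.

The bundle $TM\otimes\C$ is the sum of a line bundle and its conjugate, so its first Chern class vanishes. As $M$ is a surface, the bundle is trivial. Approximating a smooth frame by analytic sections \cite{Gr}, we get analytic complex vector fields $X_1,X_2$ that are linearly independent on any given compact set.

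Fix open sets $U\Subset U^+\Subset M$ and a small $\tau>0$, and write
\[
\Omega=U_\tau,\qquad\Omega^+=U^+_{2\tau}.
\]
We choose $\tau$ so that Propositions \ref{proU} and \ref{proL} hold on $\Omega^+$, and so that $X_1,X_2$ extend to a holomorphic frame on $\Omega^+$. Put
\[
F_j=(X_1u_j,X_2u_j):\Omega^+\to\C^2,\qquad \ell_j=\frac1k\log|F_j|,\qquad f_j=\max(\ell_j,0).
\]
The zeros of $F_j$ are those of $du_j$, with the same multiplicities. By \eqref{upper} and Cauchy's estimates,
\begin{equation}\label{fupper}
f_j\leq r+o(1)\quad\text{on }\overline\Omega.
\end{equation}

The reverse inequality fails, since $F_j$ has complex zeros. We therefore fill in the wells of $f_j$. For $\zeta\in\Omega$, define
\begin{equation}\label{defpsi}
\psi_j(\zeta)=\inf\Big\{\max_{\mathcal C}f_j:\ \mathcal C\text{ is a path in }\Omega\text{ from a point of }U\text{ to }\zeta\Big\}.
\end{equation}

\begin{theorem}\label{thm4}
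$\psi_j\to r$ uniformly on $\Omega$.
\end{theorem}

In other words, up to $o(1)$, one cannot travel from the real surface to the level $r=t$ without meeting a point where $|du_j|\geq e^{kt}$.

\section{Proof of Theorem \ref{thm4}}\label{sec3}

The paths in \eqref{defpsi} may be arbitrarily long, so we cannot integrate along them. In the first step we show that a holomorphic function of size $e^{O(k)}$ behaves as if they had length $O(k^8)$. In the second step we apply this to the Cauchy problem for \eqref{pde}.

\subsection{The first step}

The following lemma is a case of Yomdin's quantitative Sard theorem \cite{Yo}. Its combination with polynomial approximation in Lemma \ref{lmosc} follows an idea of Donaldson \cite{Do}.

\begin{lemma}\label{lmsard}
Let $h$ be a real polynomial on $\R^4$ of degree at most $D$, let $\eta>0$, and put $S=\{x:|x|\leq1,\ |\nabla h(x)|\leq\eta\}$. Then $h(S)$ has Lebesgue measure at most $CD^4\eta$, with $C$ absolute.
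\end{lemma}
\begin{proof}
Put $P=\eta^{-2}|\nabla h|^2+|x|^2$. Choose a regular value $a$, with $|a|\leq1$, of the map $(x,s)\mapsto\nabla P(x)-s\nabla h(x)$ from $\R^5$ to $\R^4$. Its preimage $Z$ is a smooth curve.

Let $c\in h(S)$ be a regular value of $h$; almost every point of $h(S)$ is one. The function $P(x)-a\cdot x$ attains its minimum on $\{h=c\}$, and the minimum is at most $3$. At a minimum point we thus have $|x|\leq3$ and $|\nabla h(x)|\leq2\eta$. Moreover $(x,s)\in Z$ for some $s$, by the Lagrange multiplier rule. Hence the measure of $h(S)$ is at most
\[
\int_{Z\cap\{|x|\leq3,\ |\nabla h|\leq2\eta\}}|dh|\leq2\eta\sum_{i=1}^4\int_{Z\cap\{|x|\leq3\}}|dx_i|.
\]
For almost every $c'$, the points of $Z\cap\{x_i=c'\}$ are non-degenerate solutions of one linear equation and four equations of degree at most $2D$. By B\'ezout's theorem there are at most $(2D)^4$ of them. So each integral on the right is at most $6(2D)^4$.
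\end{proof}

\begin{lemma}\label{lmosc}
Let $O$ be a complex surface with a Hermitian metric, let $E\subset O$ be compact, and let $A>0$. There is a constant $C$ with the following property. If $k\geq1$, $G$ is holomorphic on $O$ with $|G|\leq e^{Ak}$, and $Y\subset E$ is connected, then
\[
\diam G(Y)\leq Ck^8\Big(1+\sup_Y|dG|\Big).
\]
\end{lemma}
\begin{proof}
Cover $E$ by finitely many closed unit coordinate balls whose doubles lie in $O$. On each such ball $\mathbb B$, a Taylor polynomial of degree $D\leq Ck$ approximates $G$ within $1$ in the $C^1$ norm. Let $h$ be its real part, and put $\eta=C(1+\sup_Y|dG|)$. Then $Y\cap\mathbb B$ lies in the set $S$ of Lemma \ref{lmsard}.

By Milnor's bound \cite[Theorem 3]{Mi}, $S$ has at most $CD^4$ components. By Lemma \ref{lmsard}, $h$ maps each of them onto an interval of length at most $CD^4\eta$. Thus $\Re G(Y)$ is covered by $Ck^4$ intervals of length $Ck^4\eta$. Being connected, it has length at most $Ck^8\eta$. The same applies to $\Im G(Y)$.
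\end{proof}

\subsection{The second step}

We use Riemann's method in the complex domain, as in Vekua \cite{Ve}. The \emph{cross} through $(z_*,w_*)$ is the set $\{z=z_*\}\cup\{w=w_*\}$.

\begin{lemma}\label{lmgoursat}
Let $D_1,D_2\subset\C$ be discs of diameters $d_1,d_2$, and let $q$ be holomorphic on $D_1\times D_2$ with $|q|\leq\Lambda$. Let $X\subset D_1\times D_2$ be the cross through a point $(z_*,w_*)$ of this bidisc.

(a). There is a holomorphic solution of \eqref{pde} equal to $1$ on $X$.

(b). Every holomorphic solution of \eqref{pde} satisfies
\[
\sup_{D_1\times D_2}|u|\leq3e^{2k\sqrt{\Lambda d_1d_2}}\sup_X|u|.
\]
\end{lemma}
\begin{proof}
Equation \eqref{pde} is equivalent to
\[
u(z,w)=u(z,w_*)+u(z_*,w)-u(z_*,w_*)-k^2\int_{z_*}^z\int_{w_*}^wqu.
\]
Integrate along segments. The $n$-th power of the integral operator then has supremum norm at most $(k^2\Lambda d_1d_2)^n/(n!)^2$, also on smaller bidiscs containing $(z_*,w_*)$. Both claims follow by summing the Neumann series, since $\sum_nx^{2n}/(n!)^2\leq e^{2x}$.
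\end{proof}

We also use the two-constants theorem in the following form; see \cite[Sections 4.3 and 4.5]{Ra}.

\medskip
\noindent(T). There is an absolute constant $\theta\in(0,1)$ with the following property. Let $h$ be subharmonic on $\{|w|<2\rho\}$ with $h\leq a$. Suppose that $h\leq b\leq a$ on a continuum of diameter at least $\rho/2$ contained in $\{|w|\leq\rho\}$. Then $h\leq a-\theta(a-b)$ on $\{|w|\leq\rho\}$.
\medskip

The next proposition is the core of the proof.

\begin{proposition}\label{prokey}
Let $\zeta_0\in\overline\Omega$ and $0\leq t<r(\zeta_0)$. There is no subsequence along which one can find paths $\mathcal C_j\subset\overline\Omega$, with initial points $P_j\to\zeta_0$ and with diameters bounded below by a positive constant, such that
\begin{equation}\label{cauchy}
|u_j|+|du_j|\leq e^{kt}\quad\text{on }\mathcal C_j.
\end{equation}
\end{proposition}
\begin{proof}
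Suppose that such paths exist. Put $r_0=r(\zeta_0)$, and translate the coordinates $(z,w)$ so that $\zeta_0=(0,0)$. Write $P_j=(z_j,w_j)$ and $\mathbb D_\rho=\{|z|<\rho,\ |w|<\rho\}$. Let $\rho>0$ be so small that $\mathbb D_{4\rho}\Subset\Omega^+$ and that every $\mathcal C_j$ leaves $\mathbb D_\rho$. Constants denoted by $C$ will not depend on $\rho$.

Stop $\mathcal C_j$ at its first point on $\partial\mathbb D_\rho$. Passing to a subsequence, and exchanging $z$ and $w$ if necessary, we may assume that $|w|=\rho$ at this point. For large $j$, the projection $Y_j$ of $\mathcal C_j$ to the $w$-plane is then a continuum in $\{|w|\leq\rho\}$ of diameter at least $\rho/2$.

(1). We first show that
\begin{equation}\label{step1}
|u_j(z_j,w')|\leq e^{k(t+C\rho+o(1))}\quad\text{for }w'\in Y_j.
\end{equation}
Let $P=(z',w')\in\mathcal C_j$. By Lemma \ref{lmgoursat}, there is a solution $R$ of \eqref{pde} on $\mathbb D_{4\rho}$ that equals $1$ on the cross through $(z_j,w')$. By the same lemma and Cauchy's estimates, $|R|+|dR|\leq e^{k(C\rho+o(1))}$ on $\mathbb D_{3\rho}$. Since $u_j$ and $R$ both solve \eqref{pde}, the form
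\[
R\,\partial_zu_j\,dz+u_j\,\partial_wR\,dw
\]
is closed. Let $G$ be its primitive on $\mathbb D_{3\rho}$ with $G(0,0)=0$. Then $|G|\leq e^{Ak}$, with $A$ independent of $j$ and $P$.

On the line $z=z_j$ we have $\partial_wR=0$, so $G$ is constant. On the line $w=w'$ we have $R=1$, so $G-u_j$ is constant. These lines join $(z_j,w')$ to $P_j$ and to $P$ respectively. Therefore
\[
u_j(z_j,w')=u_j(P)-\big(G(P)-G(P_j)\big).
\]
By \eqref{cauchy}, $|dG|\leq e^{k(t+C\rho+o(1))}$ on $\mathcal C_j$. Lemma \ref{lmosc}, with $O=\mathbb D_{3\rho}$ and $Y=\mathcal C_j$, gives the same bound for $|G(P)-G(P_j)|$. This proves \eqref{step1}.

(2). Next we pass from $Y_j$ to a disc. By \eqref{upper}, the subharmonic function $k^{-1}\log|u_j(z_j,\cdot)|$ is at most $r_0+C\rho+o(1)$ for $|w|<2\rho$. By \eqref{step1} and (T), it is at most
\[
r_0-\theta(r_0-t)+C\rho+o(1)\quad\text{for }|w|\leq\rho.
\]
The choice of $\rho$ is now fixed by requiring $C\rho<\theta(r_0-t)/2$. Then, for large $j$,
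\begin{equation}\label{step2}
|u_j(z_j,w)|\leq e^{k(r_0-\theta(r_0-t)/3)}\quad\text{for }|w|\leq\rho.
\end{equation}

(3). Finally we pass from the disc to an open subset of $\Omega^+$. Since $r_0>0$, we have $r_w(\zeta_0)\neq0$. So there is $w_*$ with $|w_*|<\rho$ and $r(0,w_*)<r_0$. Put
\[
\eps=\tfrac14\min\big\{\theta(r_0-t)/3,\ r_0-r(0,w_*)\big\}.
\]
For small $\eta>0$, consider the bidisc $\{|z|<\eta\}\times\{|w|<\rho\}$ and the cross through $(z_j,w_*)$ in it. For large $j$, we have $|u_j|\leq e^{k(r_0-3\eps)}$ on this cross. On the line $z=z_j$ this is \eqref{step2}, and on the line $w=w_*$ it follows from \eqref{upper}.

Lemma \ref{lmgoursat}-(b) now gives
\[
|u_j|\leq3e^{Ck\sqrt\eta}\,e^{k(r_0-3\eps)}\leq e^{k(r_0-2\eps)}
\]
on the whole bidisc, if $\eta$ is fixed small enough and $j$ is large. Since $r>r_0-\eps$ near $\zeta_0$, this contradicts Proposition \ref{proL}.
\end{proof}

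\begin{proof}[Proof of Theorem \ref{thm4}]
Using the paths $s\mapsto\mathcal E(x,sv)$ and \eqref{fupper}, we get $\psi_j\leq r+o(1)$.

Suppose that the reverse inequality fails. Then there are $\eps>0$ and, along a subsequence, points $\zeta_j\to\zeta_0\in\overline\Omega$ with $\psi_j(\zeta_j)<r(\zeta_0)-2\eps$. In particular $r(\zeta_0)>2\eps$. By \eqref{defpsi}, there is a path $\mathcal C_j\subset\Omega$ from $\zeta_j$ to a point of $U$ on which
\[
|du_j|\leq Ce^{k(r(\zeta_0)-2\eps)}.
\]
At its real endpoint, $|u_j|\leq e^{o(k)}$. Lemma \ref{lmosc}, with $O=\Omega^+$, $E=\overline\Omega$ and $G=u_j$, shows that $|u_j|\leq e^{k(r(\zeta_0)-2\eps+o(1))}$ on all of $\mathcal C_j$. So \eqref{cauchy} holds with $t=r(\zeta_0)-\eps$ for large $j$. The diameters of the paths are bounded below because $\zeta_0\notin M$. This contradicts Proposition \ref{prokey}.
\end{proof}

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}\label{sec4}

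We keep the notation of Section \ref{subsec23}, and omit the index $j$ when it is fixed.

\begin{lemma}\label{lmpsi}
The function $\psi$ is continuous and psh on $\Omega$. It satisfies $\psi\geq f$, and it is locally constant on the open set $\{\psi>f\}$.
\end{lemma}
\begin{proof}
Clearly $\psi\geq f$. If $\zeta,\zeta'$ lie in a coordinate ball $V\subset\Omega$, then extending paths inside $V$ gives
\[
\psi(\zeta')\leq\max\{\psi(\zeta),\sup\nolimits_Vf\}.
\]
Hence $|\psi(\zeta')-\psi(\zeta)|\leq\sup_Vf-\inf_Vf$, and $\psi$ is continuous. Near a point where $\psi>f$, we may choose $V$ with $\sup_Vf<\inf_V\psi$. The same inequality then shows that $\psi$ is constant on $V$.

At such a point the sub-mean value inequality on small discs is trivial. At a point where $\psi=f$, it follows from that for the psh function $f$, because $\psi\geq f$.
\end{proof}

By Theorem \ref{thm4}, Lemma \ref{lmMA} and (P1),
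\begin{equation}\label{conv}
(dd^c\psi_j)^2\longrightarrow\frac{dA}{2\pi}\quad\text{weakly on }\Omega.
\end{equation}
It remains to compare these measures with the zeros of $F_j$. For $0<t<\tau$, put
\[
W=W_j(t)=\{\zeta\in\Omega:\psi_j(\zeta)<t\}.
\]
The function $\psi$ is not locally constant at any point of $\partial W\cap\Omega$. By Lemma \ref{lmpsi},
\begin{equation}\label{bdry}
\psi=f=\ell=t\quad\text{on }\partial W\cap\Omega.
\end{equation}
For $L>0$, define
\[
\psi^L=\begin{cases}\max(\ell,-L)&\text{on }W,\\ \psi&\text{on }\Omega\setminus W.\end{cases}
\]
Then $\ell\leq\psi^L\leq\psi$. By \eqref{bdry}, $\psi^L$ is continuous and coincides with $\ell$ on $\partial W\cap\Omega$. So the sub-mean value inequality holds at these points too, and $\psi^L$ is psh on $\Omega$.

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $U\supset E$ and $0<\eps<1/2$. Choose $\chi\in C_c^\infty(U)$ with $0\leq\chi\leq1$, $\chi=1$ on $E$, and $\int\chi\,dA\leq\Area(E)+\eps$. By (G4), the function $\chi\circ\Pi+Kr^2$ is psh on $\Omega$ for some $K>0$. Let $\phi$ be a smooth, convex, non-decreasing function on $\R$ that vanishes for $s\leq\eps$ and satisfies $s-2\eps\leq\phi(s)\leq\max(s,0)$.

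Fix $t>0$ with $3t<\tau$ and $9Kt^2\leq\eps$. Let $\omega\geq0$ be a smooth function of $r$ that equals $1$ for $r\leq2t$ and is supported in $\{r<3t\}$. Put
\[
\sigma=\omega\cdot\phi(\chi\circ\Pi+Kr^2).
\]
Then $\sigma\geq0$ vanishes outside $\Pi^{-1}(\supp\chi)$, so $\sigma\in C_c^\infty(\Omega)$. It is psh on $U_{2t}$. Moreover, $\sigma\leq\chi$ on $U$ and $\sigma\geq1-2\eps$ on $E$.

Let $j$ be large. By Theorem \ref{thm4}, $W=W_j(t)$ contains $U$, and $\overline W\cap\Omega\subset U_{2t}$.

We claim that every zero of $F$ in $W\cap\{\sigma>0\}$ is isolated. Otherwise it lies on an irreducible component $Z$ of $\{F=0\}\cap\Omega$ of positive dimension. The set $Z$ is path connected and $f=0$ on it. So $\psi$ is constant on $Z$, and $Z\subset W$. The restriction $\sigma|_Z$ is psh, has compact support, and is positive somewhere. By the maximum principle it is constant. Hence $Z$ is compact, which is impossible.

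The function $\psi-\psi^L$ is non-negative and vanishes outside $W$, while $dd^c\sigma\geq0$ on $W$. So (P1) gives
\[
\int\sigma(dd^c\psi)^2-\int\sigma(dd^c\psi^L)^2=\int(\psi-\psi^L)\,dd^c\sigma\wedge dd^c(\psi+\psi^L)\geq0.
\]
Let $L\to\infty$. By (P2) and the claim,
\[
\int\sigma(dd^c\psi_j)^2\geq\frac1{k^2}\sum_{\substack{p\in W,\ \sigma(p)>0\\ F_j(p)=0}}m(p)\sigma(p)\geq(1-2\eps)\frac{N(u_j;E)}{\lambda_j}.
\]
By \eqref{conv}, the left side tends to $\int\sigma\,dA/2\pi\leq(\Area(E)+\eps)/2\pi$. Since $\eps$ is arbitrary, \eqref{local} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $U=U^+=M$, so that $\Omega=M_\tau$, and fix $0<t<\tau$. By Theorem \ref{thm4}, for any $0<t'<t<t''<\tau$ and all large $j$,
\begin{equation}\label{squeeze}
M_{t'}\subset W_j(t)\subset M_{t''}.
\end{equation}
Thus $W=W_j(t)$ is relatively compact in $\Omega$. By \eqref{bdry}, the zeros of $F$ in $W$ form a compact analytic set, so there are finitely many of them.

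We claim that $\psi=\ell$ on $W$ outside a compact subset of $W$. Let $V$ be a component of $\{\psi>f\}$ that meets $W$. By Lemma \ref{lmpsi}, $\psi$ equals a constant $s\in(0,t)$ on $V$, so $V\subset W$. We have $\ell<s$ in $V$ and $\ell=s$ on $\partial V$. Hence $F$ maps $V$ properly into the ball of radius $e^{ks}$ in $\C^2$. Its fibers are finite, so this map is open as well as closed, and therefore onto. In particular, $V$ contains a zero of $F$.

It follows that there are only finitely many such $V$. Let $s_*\in(0,t)$ be larger than all the corresponding constants. Then $\psi=f=\ell$ on $\{s_*<\psi<t\}$, which proves the claim.

By the claim, $\psi-\psi^L$ has compact support in $W$. So (P1) gives
\[
\int_WH(dd^c\psi)^2=\int_WH(dd^c\psi^L)^2
\]
for every pluriharmonic function $H$ on $\Omega$. Let $L\to\infty$ and use (P2). Then let $j\to\infty$ and use \eqref{conv} and \eqref{squeeze}. We obtain
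\begin{equation}\label{moments}
\frac1{\lambda_j}\sum_{p\in W_j(t),\ F_j(p)=0}m(p)H(p)=\int_{W_j(t)}H(dd^c\psi_j)^2\longrightarrow\frac1{2\pi}\int_MH\,dA.
\end{equation}

Take $H=1$. As $t$ is arbitrary, \eqref{squeeze} shows that $N(u_j;M_t)/\lambda_j\to\Area(M)/2\pi$ for every $t\in(0,\tau)$. Consequently, for $0<t'<t$, only $o(\lambda_j)$ of the critical points in $M_t$ lie outside $M_{t'}$. Every weak limit $\nu$ of the measures in Theorem \ref{thm3} is thus carried by $M$, and by \eqref{moments} it satisfies $\int H\,d\nu=\int H\,dA/2\pi$.

By Proposition \ref{proU}, we may take for $H$ the real part of the holomorphic extension of any eigenfunction. The eigenfunctions span a dense subspace of $C(M)$, so $\nu=dA/2\pi$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \cite[Theorem 3]{DJN}, every sequence of $L^2$-normalized eigenfunctions of $M$ with eigenvalues tending to infinity satisfies (S). Applying Theorem \ref{thm2} with $E=M$ to a sequence of possible exceptions, we see that
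\begin{equation}\label{Nbound}
N(u_\lambda;M)\leq\Big(\frac{\Area(M)}{2\pi}+\eps\Big)\lambda
\end{equation}
for all eigenfunctions with $\lambda$ large enough. In particular $\Crit(u_\lambda)$ is finite, and the first inequality in \eqref{main} holds.

Let $\operatorname{ind}(p)$ be the index of $\nabla u_\lambda$ at a critical point $p$. In analytic coordinates, it is the signed number of real preimages, near $p$, of a small regular value of the map $(\partial_1u_\lambda,\partial_2u_\lambda)$. This value has at most $m(p)$ complex preimages near $p$. So $|\operatorname{ind}(p)|\leq m(p)$.

Put $e=\#\Extr(u_\lambda)$. Each local extremum has index $1$. By the Poincar\'e--Hopf theorem, the indices of the other critical points add up to $\chi(M)-e$, where $\chi(M)$ is the Euler characteristic. Their multiplicities therefore add up to at least $e-\chi(M)$. Hence
\[
2e-\chi(M)\leq N(u_\lambda;M),
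\]
and the second inequality in \eqref{main} follows from \eqref{Nbound} for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
In each case the normalized sequence has the Liouville measure as its only semiclassical measure. For (a) this is the quantum ergodicity theorem \cite{Sh,Z1,CdV}. For (b) it is proved in \cite{GL,ZZ}, and for (c) in \cite{Li,So}. So (S) holds, with $M$ equal to the surface, the open domain, or the hyperbolic plane, and Theorem \ref{thm2} applies.
\end{proof}

\noindent{\bf Remark 1.} Every extreme set is a component of the critical set. By Gabrielov's finiteness theorem (see \cite{BM}), the number of these components is bounded on each eigenspace. Under the hypotheses of Theorem \ref{thm1}, we therefore have $\#\Extr(u_\lambda)\leq C\lambda$ for all $\lambda>0$, and
\[
\limsup_{x\to\infty}\frac{\Gamma(x)}{x}\leq\frac{\Area(M)}{4\pi}.
\]

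\noindent{\bf Remark 2.} For any constant $c$, each component of $\{u_\lambda\neq c\}$ contains a local extremum. Under the same hypotheses, if $u$ is the $j$-th eigenfunction, then $u-c$ has at most $(1+o(1))j$ nodal domains, uniformly in $c$. For smooth metrics on the torus this number can be infinite \cite{BLS}.

\end{document}
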